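\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ab}{\mathbf A}
\newcommand{\As}{\mathcal A}
\newcommand{\Es}{\mathcal E}
\newcommand{\Gs}{\mathcal G}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ls}{\mathcal L}
\newcommand{\Ps}{\mathcal P}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Ts}{\mathcal T}
\newcommand{\Us}{\mathcal U}
\newcommand{\Xs}{\mathcal X}
\newcommand{\yy}{\mathbf y}
\newcommand{\wt}{\mathsf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
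\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Integral points on split singular quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral analogue of Manin's conjecture, with the predicted constant and with equidistribution, for every split singular quartic del Pezzo surface over $\QQ$ and every boundary that contains a singular point and defines a weak del Pezzo pair. For exactly one type of pair, a Zariski dense thin set has to be removed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture predicts the number of rational points of bounded height on a del Pezzo surface. Its analogue for integral points on the complement of a boundary goes back to Chambert-Loir and Tschinkel~\cite{CLT} and was made precise by Wilsch~\cite{Wil} and Santens~\cite{San}.

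Derenthal and Wilsch~\cite{DW} classified the boundaries with big and nef log-anticanonical class in degree at most four, and proved the expected formula for six boundaries on one quartic surface, of type $\Ab_1+\Ab_3$. Later results also concern one surface at a time. Ortmann~\cite{Ort} treated a quartic surface of type $\Ab_3$ over imaginary quadratic fields. Bernert, Derenthal, Ortmann, and Wilsch~\cite{BDOW} treated a line on the surface of~\cite{DW} over all number fields. For the smooth split quintic surface and for equidistribution, see~\cite{BD,BDW}.

We treat all split singular quartic surfaces over $\QQ$ at once, with arbitrary models and heights. The hardest boundaries are lines. For a line through the singular point of a surface of type $\Ab_1$, for instance, one essentially has to count triples of integers with $x\mid f(y,z)$ and $y\mid g(x,z)$, where $f$ and $g$ are split forms of degrees $2$ and $3$. Lines also produce a phenomenon absent from~\cite{DW}: in one case the expected formula is false on every dense open subset.

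\subsection{The counting problem}

Let $S\subset\PP^4_\QQ$ be a quartic del Pezzo surface with $\mathbf{ADE}$-singularities, and let $\rho\colon X\to S$ be its minimal desingularization. We assume that $S$ is \emph{split}, that is, $\Pic X=\Pic X_{\overline\QQ}$. For a closed subset $Z\subset S$, put
\[
D=\rho^{-1}(Z)_{\mathrm{red}},\qquad U=X\setminus D,\qquad L=-K_X-D.
\]
We call $Z$ a \emph{singular boundary} if
\begin{enumerate}[label=(\alph*)]
\item $Z$ is a nonempty set of $\Ab$-singularities and $L$ is big, or
\item $Z$ is a line containing a singular point, and the components of $D$ form a chain.
\end{enumerate}
By \cite[Theorem~10]{DW}, the nonzero boundaries on $X$ for which $L$ is big and nef come from (a) with $\#Z=1$, from (b), or from a line in the smooth locus. We call $(S,Z)$ \emph{exceptional} if $S$ has type $\Ab_4$ and $Z$ is as in (b).

Let $\Us$ be a flat separated model of $U$ of finite type over $\ZZ$. Let $H$ be the height given by an adelic metric on $L$, continuous at infinity and locally constant at the primes. Let $V\subset X$ be the complement of the negative curves, and
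\[
N(B)=\#\{P\in\Us(\ZZ)\cap V(\QQ)\mid H(P)\le B\}.
\]

\begin{theorem}\label{thm:main}
Let $Z$ be a singular boundary such that $(S,Z)$ is not exceptional, and let $n$ be the number of components of $D$. Put $b=7-n$ if they are pairwise disjoint, and $b=8-n$ otherwise. Then
\[
N(B)=(c+o(1))B(\log B)^{b-1},
\]
where $c$ is the predicted constant~\eqref{eq:c}. It is positive if $\Us(\ZZ_p)\ne\emptyset$ for all $p$.
\end{theorem}

The exception is necessary.

\begin{theorem}\label{thm:exception}
Let $S$ be the surface $x_0x_1-x_2x_3=x_0^2-x_1x_3-x_2x_4=0$ of type $\Ab_4$, and $Z=\{x_0=x_2=x_3=0\}$. Define $\Us$ by the same equations, and let $H$ be the Weil height of $(x_0:x_2:x_3)$. With $c$ as in~\eqref{eq:c},
\[
N(B)\sim\Bigl(c+\frac{\pi^2}{54}\prod_p\Bigl(1-\frac1p\Bigr)^2\Bigl(1+\frac2p+\frac2{p^2}\Bigr)\Bigr)B(\log B)^2 .
\]
The same holds if $V$ is replaced by any dense open subset of $V$. The excess comes from the thin set on which $x_0x_2$ is a square.
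\end{theorem}

\subsection{The expected asymptotic formula}

For local coordinates $x,z$, let $H_v=\|(\mathrm dx\wedge\mathrm dz)\otimes1_D\|_v$. Then $H=\prod_vH_v$, and the Tamagawa measure on $U(\QQ_v)$ is $\tau_v=H_v^{-1}\dd x\dd z$. A \emph{test function} is a product $\Phi=\prod_v\Phi_v$, where $\Phi_\infty$ is continuous on $X(\RR)$, each $\Phi_p$ is locally constant with compact support in $U(\QQ_p)$, and $\Phi_p=1_{\Us(\ZZ_p)}$ for almost all $p$. Put
\[
c_\fin(\Phi)=\prod_p(1-1/p)^{\rk\Pic U}\tau_p(\Phi_p).
\]

A maximal face $A$ of the Clemens complex is an isolated component of $D$ or a pair of intersecting components. Let $D_A$ be the corresponding curve or point. Near $D_A(\RR)$, the measure $\tau_\infty$ has the form $\kappa\dd u_1\dd u_2/|u_1|$ or $\kappa\dd u_1\dd u_2/|u_1u_2|$, with $\kappa$ continuous and positive. The residue measure $\tau_A$ is $2\kappa(0,u_2)\dd u_2$ or the point mass $4\kappa(0,0)$, respectively.

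Let $U_A$ be the complement in $X$ of the components of $D$ not in $A$. Let $\Pi_A$ be the polytope of all $h\in\Hom(\Pic U_A,\RR)$ that are nonnegative on effective classes and satisfy $h(L)=1$. Let $\alpha_A$ be its volume for the measure $\mathrm dh/\mathrm dh(L)$, normalized by $\Hom(\Pic U_A,\ZZ)$. Summing over the faces of maximal dimension, put
\begin{equation}\label{eq:c}
c(\Phi)=c_\fin(\Phi)\sum_A\alpha_A\tau_A(\Phi_\infty),\qquad c=c\Bigl(\prod_p1_{\Us(\ZZ_p)}\Bigr).
\end{equation}
The components of $D$ are independent in $\Pic X$, so $b=\rk\Pic U+\max_A\#A$. Thus $b$ and $c$ are the constants of \cite[\S1.2]{DW}.

\begin{theorem}\label{thm:abstract}
Let $Z$ be a singular boundary. There is a thin set $\Ts\subset V(\QQ)$, empty unless $(S,Z)$ is exceptional, such that for every test function $\Phi$,
\[
\sum_{P\in V(\QQ)\setminus\Ts,\ H(P)\le B}\Phi(P)=(c(\Phi)+o(1))B(\log B)^{b-1}.
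\]
\end{theorem}

This contains all six cases of \cite[Theorem~2]{DW}, including the one in which $L$ is not nef. Unlike \cite[Theorem~1]{DW}, it has no explicit error term. It also falls short of the full classification: we do not treat cubic surfaces, or lines in the smooth locus of quartic surfaces, where our basic Lemma~\ref{lem:bundles} is not available.

\subsection{Strategy of the proof}

We do not use universal torsors. Projection from a singular point gives two fibrations of $U$ by affine lines (Section~\ref{sec:bundles}). Every point lies, for at least one of them, on a fiber that is long enough for counting. Pairs of conic bundles were used in this way for rational points by de la Bret\`eche and Browning~\cite{BB}. Counting along the fibers (Section~\ref{sec:base}) leaves divisor sums over the base, in very skew boxes.

Two of these sums are difficult, and we treat them in Section~\ref{sec:divisor}. One is a triple divisor correlation with a very short average over the shift. For it we use the Fourier uniformity method of Matom\"aki, Radziwi\l\l, and Tao~\cite{MRT}, in the form given to it by Walsh~\cite{Wal}; see \cite{MRSTT,Wan} for unrestricted divisor functions. The other counts divisors of $\alpha qw^2+\beta d$. Grimmelt and Merikoski~\cite{GM2} treated $qw^2+1$ with $q$ and $w$ of equal size. We need all other ranges, and use spectral theory in the spirit of~\cite{GM1}, with an average over the level.

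In Section~\ref{sec:counting} we evaluate the sums over the base. Section~\ref{sec:constant} proves Theorems~\ref{thm:main} and~\ref{thm:abstract}, and Section~\ref{sec:exception} proves Theorem~\ref{thm:exception}. Throughout, $\Ls=\log B$, $e(x)=e^{2\pi ix}$, and $\tau(n)$ is the divisor function.

\section{Classification of the conic bundles}\label{sec:bundles}

Fix a connected component $D'$ of $D$ and a singular point $Q\in\rho(D')$, and let $D_Q$ be the chain above $Q$. If $Z$ is a line through two singular points, we take $Q$ of type $\Ab_1$. This is possible since $S$ has at most one singularity of another type \cite[\S8.6]{Dol}. For a conic bundle $X\to\PP^1$, let $F$ be the class of a fiber, $m_C$ the multiplicity of a vertical curve $C$ in its fiber, and $R=\sum(m_C-1)C$.

\begin{lemma}\label{lem:bundles}
There are conic bundles $\pi_1,\pi_2\colon X\to\PP^1_\QQ$, possibly equal, for each of which one component $D_0$ of $D_Q$ is a section and all other components of $D$ are vertical. The sum $T_1+T_2$ of their classes $T=-K_X-D_0-2F+R$ is effective.
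\end{lemma}
\begin{proof}
Projection from $Q$ is given by the base point free class $L_Q=-K_X-D_Q$, of self-intersection $2$. It maps $X$ birationally onto a quadric, so it factors through $\PP^1\times\PP^1$ or $\mathbb F_2$. The rulings give conic bundles with $L_Q=F_1+F_2$, or with $F_1=F_2$ and $L_Q=2F_1+C_0$, where $C_0$ is the $(-2)$-curve above the vertex. From $L_Q.F_i=1$ we get $D_Q.F_i=1$. Every component $C$ of $D-D_Q$ has $L_Q.C=0$, so it is vertical or equal to $C_0$. In the latter case $2F_1-L$ is effective and $L$ is not big. Finally, each $T_i-(L_Q-2F_i)$ is effective.
\end{proof}

Choosing logarithmic Weil heights for a basis of $\Pic X$, we attach a linear form $h_P$ on $\Pic X$ to each $P\in X(\QQ)$. The effective cone is generated by the negative curves. Hence there is a constant $c_0$ with
\begin{equation}\label{eq:cover}
\max\{h_P(T_1),h_P(T_2)\}\ge-c_0\qquad(P\in V(\QQ)).
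\end{equation}

Let $\pi$ be one of the two bundles. Call a fiber \emph{marked} if it contains a component of $D'$. As $D'$ is a chain, at most two fibers are marked. Let $\Es_c$ be the set of components of $\pi^{-1}(c)$ not in $D$, and $r_c=\#\Es_c$.

\begin{lemma}\label{lem:fibers}
Every fiber has one of the following types.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item A reduced chain, with $r_c\ge1$.
\item $C'+2E+C''$, where $C'\subset D'$ meets $D_0$, and $E\in\Es_c$.
\item $C'+2C+C''+2E$, where $C'$ meets $D_0$, the curves $C',C,C''$ lie in $D'$, and $\Es_c=\{E\}$. In this case $S$ has type $\Ab_4$.
\end{enumerate}
There is at most one $c$ such that $m_E=2$ for all $E\in\Es_c$.
\end{lemma}
\begin{proof}
Singular fibers consist of $(-1)$- and $(-2)$-curves, and their numbers $n_c$ of components satisfy
\begin{equation}\label{eq:four}
\textstyle\sum_c(n_c-1)=4.
\end{equation}
A reduced singular fiber is a chain with two $(-1)$-curves, at most one of which lies in $D$. A nonreduced fiber has a single $(-1)$-curve $E$, and all its components are double except for two $(-2)$-curves $C',C''$. One of these, say $C'$, meets $D_0$ and hence lies in $D_Q$. If $n_c\ge4$, the $(-2)$-curves form a diagram $\mathbf D_{n_c-1}$ inside the chain $D_Q$. Thus $n_c=4$ and $E\not\subset D$, which is (III). If $n_c=3$ and $E\subset D$, then $Z$ is a line through two singular points and $D_Q\supset D_0+C'$, contrary to the choice of $Q$.

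If the last assertion fails, there are two fibers $C_i'+2E_i+C_i''$ with $C_i''\subset D$, and $D_Q=C_1'+D_0+C_2'$. Then $L_Q.D_0=0$, so $L_Q=2F+D_0$ and $L=D_Q+2E_1+2E_2$. This is orthogonal to the nef class $E_1+D_Q+E_2$, so it is not big.
\end{proof}

We speak of the \emph{marked case} if some fiber is marked, and of the \emph{unmarked case} if $D'=D_0$. Choose coordinates $(s:t)$ on $\PP^1$, and put $x=t/s$. We place the marked fibers over $x=0,\infty$, and let the one over $0$ be marked in the marked case. If there are only two singular fibers, we place them over $0,\infty$. If two fibers are marked, we consider only points with $|x|\le1$; the others are treated by exchanging $s$ and $t$. By~\eqref{eq:four}, one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item No fiber has type (III), and all fibers over $x\ne0$ are reduced.
\item We are not in case (A), and the singular fibers are those over $0$ and $\infty$.
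\item The fiber over $\infty$ has type (II), and there are two more singular fibers, over $0$ and some $c$, with two components each.
\end{enumerate}
In case (C), $D$ contains a $(-1)$-curve and so is connected. Hence $r_0=1$ and $r_\infty=r_c=2$.

Let $\Sigma$ consist of $0$, $\infty$, and the points with singular fiber. Let $\ell_c(s,t)$ be a primitive linear form vanishing at $c\in\Sigma$, with $\ell_0=t$ and $\ell_\infty=s$, and let $\Es=\bigcup_{c\in\Sigma}\Es_c$. The complement $X^\circ$ of $D_0\cup\pi^{-1}(\Sigma)$ is $(\PP^1\setminus\Sigma)\times\mathbb A^1$, with coordinates $(x,z)$. We represent $L$ and $T$ by the divisors $-\dv(\mathrm dx\wedge\mathrm dz)-D$ and $\dv(\partial_z)-D_0$. Contracting the form with the vector field gives
\begin{equation}\label{eq:T}
T=L+(D-D_0)+R-2\pi^*(\infty).
\end{equation}

To describe the fiber over $c$, contract its components other than the one meeting $D_0$. This gives coordinates $\tilde x,\tilde z$ near the resulting smooth fiber. Here $\tilde x$ is a parameter at $c$, equal to $x^{\pm1}$ for $c=0,\infty$, and $\tilde z\in\QQ(x)^\times z+\QQ(x)$.
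\begin{itemize}
\item In type (I), only smooth points of the fiber are blown up. A component $C$ at distance $j$ from the one meeting $D_0$ has a chart $(\tilde x,(\tilde z-\zeta_C(\tilde x))/\tilde x^j)$ with a polynomial $\zeta_C$. Its coefficient in $\dv(\partial_{\tilde z})$ is $-j$.
\item In type (II), we blow up $\tilde x=\tilde z=0$ and then the node. Both new curves have coefficient $-1$.
\item In type (III), we also blow up a point $\tilde z^2/\tilde x=\gamma\in\QQ^\times$ of the double component. The new curve has coefficient $-2$.
\end{itemize}
If $Z$ is a line and $\pi$ has a fiber of type (III), let $\Ts$ be the set of $P\in V(\QQ)$ for which $\gamma x$ is a square. This happens for at most one $\pi_i$: the two sections are then the two ends of $D_Q$, and the $(-1)$-curve of $D$ has to meet $D_0$. Otherwise let $\Ts=\emptyset$.

In the marked case, let $\As$ be the set of edges of the Clemens complex of $D'$ lying over $x=0$. By the charts above, for $A\in\As$ there are $\zeta\in\QQ(x)$ and local equations $u_1,u_2$ of the two curves such that
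\begin{equation}\label{eq:corner}
x\text{ and }z-\zeta(x)\text{ are Laurent monomials in }u_1,u_2\text{ with exponent matrix in }\mathrm{GL}_2(\ZZ).
\end{equation}
Hence $L=-\dv(x(z-\zeta))$ near $D_A$. In the unmarked case, let $\As$ consist of the face $\{D_0\}$.

Put $\Sigma'=\Sigma\setminus\{0\}$ in the marked case and $\Sigma'=\Sigma$ otherwise. Let
\[
\Hs=\Bigl\{\yy\in\RR^\Es\Bigm|\textstyle\sum_{E\in\Es_c}m_Ey_E\text{ has the same value }y_F\text{ for all }c\in\Sigma'\Bigr\},
\]
with the measure normalized by $\Hs\cap\ZZ^\Es$, and let $k=\dim\Hs$. Since $\rk\Pic U=1+\sum_c(r_c-1)$, we have $k=\rk\Pic U+\#A-1$ for $A\in\As$.

\begin{lemma}\label{lem:lattice}
For $A\in\As$, the map $h\mapsto(h(L),(h(E))_{E\in\Es})$ is an isomorphism from $\Hom(\Pic U_A,\ZZ)$ to $\ZZ\oplus(\Hs\cap\ZZ^\Es)$.
\end{lemma}
\begin{proof}
Such an $h$ is given by its values on $\Es\cup A$, subject to taking the same value on all fibers over $\Sigma$. In the unmarked case, $D_0$ has coefficient $1$ in $L$. In the marked case, the value $h(L)$ and the condition at $c=0$ are two linear equations for the two values on $A$. Their matrix is unimodular by~\eqref{eq:corner}.
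\end{proof}

We use this to regard $\Pi_A$ as a polytope in $\Hs$, of volume $\alpha_A$.

\section{Passage to the base}\label{sec:base}

By linearity and a partition of unity, we may assume that all $\Phi_v\ge0$ and that $\Phi_\infty$ vanishes near $D\setminus D'$. Let $\Ss\ni2$ be a finite set of primes outside which all our data have good reduction and $\Phi_p=1_{\Us(\ZZ_p)}$. Choose nonnegative local Weil functions $\lambda_{C,v}$ for prime divisors $C$, given by the model for $p\notin\Ss$, and extend them linearly. For $P\in X^\circ(\QQ)$ and $E\in\Es$, put
\[
\eta_E=\prod_pp^{\lfloor\lambda_{E,p}(P)/\log p\rfloor}.
\]
Write $\pi(P)=(s:t)$ with coprime integers and $s>0$. If $\Phi(P)\ne0$, then
\begin{equation}\label{eq:torsor}
\ell_c(s,t)=u_c\prod_{E\in\Es_c}\eta_E^{m_E}\qquad(c\in\Sigma),
\end{equation}
with $u_c$ in a fixed finite set of $\Ss$-units. If moreover $P\in V$ and $H(P)\le B$, then $\|s,t\|=\max\{s,|t|\}\le B^{c_1}$ for a constant $c_1$, since $L$ is big.

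\begin{lemma}\label{lem:local}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each place $v$, $x\in\QQ_v\setminus\Sigma$, and $Y>0$, the set of $z\in\QQ_v$ with $\exp\lambda_{T,v}(x,z)\le Y$ is covered by $O_v(1)$ balls of radius $Y$.
\item Let $p\notin\Ss$, let $(s,t)\in\ZZ_p^2$ be primitive, and let $v_E\ge0$ satisfy $\sum_{E\in\Es_c}m_Ev_E=v_p(\ell_c(s,t))$ for all $c$. Let $\Omega_p$ be the set of $z$ such that $(x,z)\in\Us(\ZZ_p)$ meets each $E\in\Es$ with multiplicity $v_E$. It is empty if $v_E,v_{E'}>0$ for two disjoint curves. Otherwise it consists of $\nu_p$ balls of radius $\exp\lambda_{T,p}$, with at most two maximal proper subballs removed, and none if all $v_E=0$.

Here $\nu_p=1$, unless $v_E>0$ in a fiber $\pi^{-1}(c)$ of type \textup{(III)}. In that case $\nu_p=1+\bigl(\frac{\gamma u\ell'}p\bigr)$, where $\{\ell_c,\ell'\}=\{s,t\}$ and $u=\ell_c/p^{2v_E}$.
\end{enumerate}
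\end{lemma}
\begin{proof}
Both statements are clear away from $\Sigma$. Near $c\in\Sigma$ we may use $\tilde x,\tilde z$, since this change multiplies radii and $\exp\lambda_{T,v}$ by the same factor. We drop the tildes.

In type (I), $\exp\lambda_{T,v}$ has the order of $|z|$ near $D_0$, of $|z-\zeta_C|$ near the point where $C$ meets its predecessor, and of $|x|^j\gg|z-\zeta_C|$ near the other points of $C$ outside its successors. In type (II) it is $\gg|z|$. In type (III) the same holds away from $E$, and near $E$ it is
\[
\asymp|z|\max\{|z|,|z^2/x-\gamma|\}\gg\min|z\pm\sqrt{\gamma x}|.
\]
So $\exp\lambda_{T,v}$ always dominates the distance from $z$ to one of $O(1)$ points. This gives (i).

For (ii) in type (I), suppose that only $v_E$ is positive. The condition is that the fiber coordinate in the chart of $E$ is integral and not congruent to the at most two centers blown up on $E$. If also $v_{E'}>0$ for a successor $E'$, the condition is $v_p(z-\zeta_{E'})=jv_p(x)+v_{E'}$. In type (II) it is $v_p(z)=v_p(x)-v_E$ if $v_E>0$, and $v_p(z)\ge v_p(x)$ otherwise. In type (III) it is $z^2/x\equiv\gamma\bmod p^{v_E}$, that is, $z\equiv\pm\sqrt{\gamma x}\bmod p^{2v_E}$.
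\end{proof}

Write $\operatorname{vol}\Omega_p=\nu_p\theta_p\exp\lambda_{T,p}$. The number $\theta_p$ depends only on the set of $E$ with $v_E>0$. It is $1$ if this set is empty, $0$ if it contains two disjoint curves, and in $[1-2/p,1]$ otherwise. By~\eqref{eq:T},
\begin{equation}\label{eq:density}
|s|_p^{-2}\int_{\Omega_p}H_p^{-1}\dd z=\nu_p\theta_p\prod_Ep^{(m_E-1)v_E}.
\end{equation}
For any $p$, let $\Psi_p(s,t)=|s|_p^{-2}\int\Phi_pH_p^{-1}\dd z$ on primitive pairs, and $\Psi_p=0$ on other pairs. This function is invariant under $\ZZ_p^\times$, and
\begin{equation}\label{eq:Psi}
\int_{\ZZ_p^2}\Psi_p\dd s\dd t=(1-1/p)\tau_p(\Phi_p).
\end{equation}

Let $\Xs$ be the set of solutions $\xi=(s,t,(\eta_E))$ of~\eqref{eq:torsor} in integers with $s,\eta_E>0$ and $\|s,t\|\le B^{c_1}$, without coprimality conditions. We require $|t|\le s$ if two fibers are marked, and that $\gamma st$ is not a square if $\Ts$ is defined by $\pi$. For $\xi\in\Xs$, define $\theta_p(\xi)$ using $v_E=v_p(\eta_E)$. If $\Es_c=\{E\}$ has type (III), let
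\[
\nu(\xi)=\nu(\gamma u_c\ell';\eta_E),\qquad\text{where}\quad\nu(n;g)=\prod_{p\mid g,\ p\notin\Ss}\Bigl(1+\Bigl(\frac np\Bigr)\Bigr).
\]
If there is no such fiber, let $\nu(\xi)=1$. Put $\yy(\xi)=(\log\eta_E/\Ls)_E$ and
\[
\wt(\xi)=\frac{\prod_E\eta_E^{m_E-1}}{|t|\,\|s,t\|}\quad\text{(marked case)},\qquad\wt(\xi)=\frac1{\|s,t\|^2}\quad\text{(unmarked case)}.
\]

\begin{lemma}\label{lem:upper}
The number of $P$ above a given $\xi$ with $\Phi(P)\ne0$, $h_P(T)\ge-c_0$, and $H(P)\le B'$ is $O(\nu(\xi)\wt(\xi)B')$. In the marked case, requiring $\lambda_{E,\infty}(P)\ge K$ for some $E\in\Es_0$ saves a factor $e^{-K}$.
\end{lemma}
\begin{proof}
Near a marked fiber over $0$, we have $D'-D_0+R\le\pi^*(0)-\sum_{E\in\Es_0}E$. So~\eqref{eq:T} gives
\[
1\ll\exp\sum_v\lambda_{T,v}(P)\ll\wt(\xi)B'e^{-K},
\]
with $K=0$ for the first statement. The finite part $Y=\exp\sum_p\lambda_{T,p}(P)$ is determined by $\xi$ up to a bounded factor. By Lemma~\ref{lem:local}, $z$ lies in $O(\nu(\xi))$ arithmetic progressions of difference $\asymp1/Y$, and in $O(1)$ intervals of length $O(\wt(\xi)B'e^{-K}/Y)$.
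\end{proof}

\section{Divisor sums}\label{sec:divisor}

The notation in this section is independent of the geometry.

\subsection{Square roots on average}

For odd $g$, write the number of square roots of $n$ modulo $g$ as $\varrho(n;g)=\sum_{r\mid g}\chi_r(n)$. Then $\chi_r(n)$ is multiplicative in $r$, and it is the Jacobi symbol for squarefree $r$.

\begin{lemma}\label{lem:roots}
Let $M$ be even, and let $I\subset[1,Y]$ be an arithmetic progression of difference $M$. Uniformly in $a\ne0$,
\[
\sum_{1<r\le G,\ (r,aM)=1}\frac1r\Bigl|\sum_{d\in I}\chi_r(ad)\Bigr|\ll Y^{8/9}\log2G .
\]
\end{lemma}
\begin{proof}
We have $\chi_r(n)=r^{-1}\sum_{(h,r)=1}\sum_{w\bmod r}e(h(w^2-n)/r)$. By the size of Gauss sums, $|\chi_r|\le r^{1/2}$, and the sum over $I$ is $O(r^{1/2}\log r)$. This suffices for $r\le Y^{3/2}$.

For larger $r$, write $r=r_0r_1$ with coprime factors, $r_0$ squarefull and $r_1$ squarefree. Since $\chi_{r_0}(ad)=0$ unless $r_0\mid d^2$, the terms with $r_0>Y^{1/4}$ contribute $Y^{7/8+o(1)}\log2G$. In the other terms $r_1>Y^{5/4}$. For $|c_d|\le1$, the P\'olya--Vinogradov inequality gives
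\[
\sum_{r_1\le K,\ r_1\text{ odd}}\Bigl|\sum_{d\le Y}c_d\Bigl(\frac d{r_1}\Bigr)\Bigr|^2\ll(KY+Y^3)\log2Y.
\]
So each dyadic range of $r_1$ contributes $r_0^{-1/2}Y^{7/8+o(1)}$, and we sum over $r_0$.
\end{proof}

In particular, uniformly in $a$,
\begin{equation}\label{eq:nu}
\sum_{d\le Y,\ g\le G}\nu(ad;g)\ll GY(1+Y^{-1/9}\log2G),\qquad\sum_{d,g\le B^{O(1)}}\frac{\nu(ad;g)}{dg}\ll\Ls^2 .
\end{equation}

\subsection{Three linear forms}

The next result is a variant of the type II estimates in~\cite{MRSTT}. We include a proof, which follows the method of~\cite{Wal}.

\begin{prop}\label{prop:three}
Fix $\eps>0$. Let $N^\eps\le P$ and $P^{10}\le Y\le N^{1-\eps}$, and let $\Ps$ be the set of primes in a subinterval of $(P,2P]$. Let $\beta\ll\tau$. Suppose that for every $A$, the sum of $\beta$ over any progression of integers $\asymp N/P$ with difference at most $(\log N)^A$ is $O_A(NP^{-1}(\log N)^{-A})$. Put $f_1=1_\Ps*\beta$, and let $f_2,f_3\ll\tau^{O(1)}$. Let $\ell_1,\ell_2,\ell_3,t$ be fixed pairwise independent integral linear forms in $s,t$. Then
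\[
\sum_{s,t}\prod_{i=1}^3f_i(|\ell_i(s,t)|)\ll_ANY(\log N)^{-A}
\]
for every $A$, if $s\asymp N$ and $t\ll Y$ run over progressions of fixed difference.
\end{prop}
\begin{proof}
Cut the range of $s$ into blocks of length $Y$. In each block, detect the conditions on $s,t$ and the linear relation between the $\ell_i$ by additive characters. This bounds its contribution by $(\log N)^2\|\widehat f_1\|_\infty\|f_2\|_2\|f_3\|_2$, where each $f_i$ is restricted to any interval containing the values of $|\ell_i|$. By H\"older's inequality and the moments of $\tau$, it suffices to prove, after changing $N,Y$ by constant factors, that
\begin{equation}\label{eq:uniform}
\int_N^{2N}\sup_\alpha\Bigl|\sum_{n\in I_x}f_1(n)e(n\alpha)\Bigr|\dd x\ll_ANY(\log N)^{-A},\qquad I_x=(x,x+xY/N].
\end{equation}

Suppose that this fails. We write $\lesssim$ for inequalities up to fixed powers of $\log N$, and say \emph{many} for a proportion $\gtrsim1$. There is a step function $\alpha_0$ such that the sum in~\eqref{eq:uniform} at $\alpha=\alpha_0(x)$ is $\gtrsim Y$ for many $x$. We keep only these $x$.

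\emph{Scaling down.} For many pairs $(x,p)$,
\[
\Bigl|\sum_{m\in I_{x/p}}\beta(m)e(mp\alpha_0(x))\Bigr|\gtrsim Y/P,
\]
and the mean square of $\beta$ within distance $O(Y/P)$ of $x/p$ is $\lesssim1$. Divide the range of $x/p$ into cells of length $YP^{-1}(\log N)^{-C}$. For large $C$, the lower bound persists when $I_{x/p}$ is moved within its cell. By the large sieve, the frequencies $p\alpha_0(x)$ belonging to one cell lie in $\lesssim1$ arcs of length $P/Y$. Choosing the most popular arc gives a function $\alpha_{-1}$, constant on cells, such that
\begin{equation}\label{eq:link}
\|p\alpha_j(x)-\alpha_{j-1}(x/p)\|\ll P^{1-j}/Y
\end{equation}
holds with $j=0$ on a set $\Gs_0$ of many pairs $(x,p)$.

\emph{Scaling up.} Suppose that~\eqref{eq:link} holds on a set $\Gs_j$ of many pairs with $x\asymp NP^j$. After shrinking $\Gs_j$, every $x$ that occurs does so with many $p$. For $z\asymp NP^{j+1}$, join distinct primes $p,p'$ if $(z/p,p')$ and $(z/p',p)$ lie in $\Gs_j$. By Cauchy--Schwarz in the variable $z/pp'$, this graph has many edges for many $z$. Fix such a $z$ and real representatives $\vartheta_p$ of $\alpha_j(z/p)$. On an edge, $\|p'\vartheta_p-p\vartheta_{p'}\|\ll P^{1-j}/Y$. By the Chinese remainder theorem, there are integers $a_{pp'}$ such that $\gamma_{pp'}=(\vartheta_p+a_{pp'})/p$ satisfies
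\[
\|\gamma_{pp'}-\gamma_{p'p}\|\ll P^{-1-j}/Y.
\]
Sum this around a cycle of four distinct primes $p_1,\dots,p_4$. We find that $\sum_i(a_{p_ip_{i+1}}-a_{p_ip_{i-1}})/p_i$ is within $O(P^{-11})$ of an integer. So each of its terms is an integer, and $\gamma_{p_1p_2}\equiv\gamma_{p_1p_4}\bmod1$. There are many such cycles, so some edge $p_1p_2$ lies on cycles with many different $p_4$. Put $\alpha_{j+1}(z)=\gamma_{p_1p_2}$. The pairs $(z,p_4)$ form a set $\Gs_{j+1}$ of many pairs satisfying~\eqref{eq:link} with $j+1$, and $z/p_4$ occurs in $\Gs_j$.

\emph{A global frequency.} Iterate up to a bounded $j$ with $P^j\ge N^2$. Take $z$ occurring in $\Gs_j$, and let $\gamma=\alpha_j(z)$. Following the pairs downwards gives
\[
\|n\gamma-\alpha_0(z/n)\|\ll1/Y,\qquad\|n'\gamma-\alpha_{-1}(z/n')\|\ll P/Y
\]
for many integers $n\asymp P^j$ with $z/n$ occurring in $\Gs_0$, and for many integers $n'\asymp P^{j+1}$. The function $\alpha_{-1}(z/n')$ is constant on intervals of $n'$ of length $K\gtrsim P^{j+1}Y/N$. Taking differences, $\|m\gamma\|\ll P/Y$ for many $m\le K$. Vinogradov's lemma \cite[Lemma~3.2]{GT} gives $\gamma=a/r+\vartheta$ with $r\lesssim1$ and $|\vartheta|\lesssim P/(YK)$. Hence $u_0=2\pi z\vartheta$ satisfies $|u_0|\lesssim N^2/Y^2$, and at the points $x=z/n$,
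\[
\alpha_0(x)\in\tfrac1r\ZZ+u_0/(2\pi x)+O(1/Y).
\]
Among these points there are $\gtrsim N/Y$ with disjoint intervals $I_x$. On $I_x$, the function $u_0(m/x-\log m)$ of $m$ has variation $\lesssim1$. We split into classes modulo $r$, sum by parts, and average over intervals of relative length $\eta=Y/(NP)$. For some classes $a_1,a_2$ modulo $r$, this gives
\begin{equation}\label{eq:major}
\int_0^\infty\Bigl|\sum_{x<pm\le x(1+\eta)}\beta(m)(pm)^{iu_0}\Bigr|^2\frac{\mathrm dx}x\gtrsim(\eta N)^2,
\end{equation}
where $p\in\Ps$, $m\asymp N/P$, $p\equiv a_1$, and $m\equiv a_2$.

\emph{Contradiction.} By Plancherel's theorem, the left side of~\eqref{eq:major} is
\[
\frac1{2\pi}\int_\RR\Bigl|\sum_pp^{iu}\Bigr|^2\Bigl|\sum_m\beta(m)m^{iu}\Bigr|^2\Bigl|\frac{(1+\eta)^{i(u-u_0)}-1}{u-u_0}\Bigr|^2\dd u.
\]
Without the first factor, the integral is $\lesssim(\eta N/P)^2$, by Plancherel's theorem again. Given $A$, the Vinogradov--Korobov zero-free region gives $\sum_pp^{iu}\ll P(\log N)^{-A}$ for $(\log N)^{A'}\le|u|\le N^3$, with a suitable $A'$. For smaller $|u|$, the hypothesis on $\beta$ saves any power of $\log N$. Larger $|u|$ contribute $o(1)$. This contradicts~\eqref{eq:major}.
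\end{proof}

\subsection{A cubic polynomial}

\begin{prop}\label{prop:cubic}
Fix $\eps>0$, an even $M$, integers $\alpha>0$ and $\beta\ne0$ whose prime factors divide $M$, and smooth functions $\psi_i$ supported in $[1,2]$. Let $N=QW^2$, and suppose that
\[
Q,W,Y,G\ge N^\eps,\quad Y\le N^{1-\eps},\quad G\le N^{1/2},\quad\max\{Q/W,W/Q\}\ge N^\eps.
\]
If $q,w,d$ run over fixed classes modulo $M$, then for some $\delta=\delta(\eps)>0$,
\[
\sum_{q,w,d}\sum_{(g,M)=1}\psi_1\Bigl(\frac qQ\Bigr)\psi_2\Bigl(\frac wW\Bigr)\psi_3\Bigl(\frac dY\Bigr)\psi_4\Bigl(\frac gG\Bigr)\Bigl(1_{g\mid\alpha qw^2+\beta d}-\frac1g\Bigr)\ll QWYN^{-\delta}.
\]
\end{prop}
\begin{proof}
Write $gg'=\alpha qw^2+\beta d$.

\emph{Case 1: $Q\ge WN^\eps$.} Fix $w,d$, and $j=(g,w^2)$. There are no solutions unless $j\mid d$. If $j\mid d$, the condition is $g'\equiv a\overline{(g/j)}$ modulo $m=\alpha Mw^2/j$, for some $a$ with $(a,m)\ll(d,w^2)$. Apply Poisson summation in $g'$. By Weil's bound for incomplete Kloosterman sums in $g/j$, the nonzero frequencies contribute $N^{o(1)}(d,w^2)(W+G/W^2)$. This is acceptable since $G/W^2\le Q^{1/2}$. The zero frequency replaces the divisibility condition by $1_{j\mid d}\,j/g$. The weighted mean of $j1_{j\mid d}$ over $d$ is $1+O(j/Y)$, and $\sum_{g\asymp G}(g,w^2)/g\le N^{o(1)}$.

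\emph{Case 2: $Q\le WN^{-\eps}$ and $Y\ge W$.} Then $Y\ge N^{(1+\eps)/3}$. Fix $q,w$, and the class of $g$ modulo $\beta M$, and apply Poisson summation in $g'$. The zero frequency gives the term $1/g$. The frequencies $0<|h|\le N^{o(1)}G/Y$ have smooth weights of size $Y/G$ and phases $e(-h\alpha qw^2/(\beta Mg))$. By van der Corput's second derivative test in $g$, they contribute $N^{o(1)}((N/Y)^{1/2}+N^{1/4})$, which is acceptable.

\emph{Case 3: $Q\le WN^{-\eps}$ and $Y\le W$.} Let $\varsigma>0$ be small in terms of $\eps$. If $G\le WN^{-\varsigma}$, sum over $w$ first. With $j=(g,q)$, the number of roots $w$ modulo $g$ is $1_{j\mid d}\,j\varrho(-\alpha\beta qd/j^2;g/j)$, and Lemma~\ref{lem:roots} for the sum over $d/j$ gives the result. So it suffices to show that, for $WN^{-\varsigma}\le G\le N^{1/2}$, the weighted number of solutions is independent of $G$ up to an acceptable error. By the divisor bound, we may omit all $(q,d)$ for which $-\alpha\beta qd$ is a square.

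Fix $q$, put $n=\alpha M^2q$, and attach to $(g,w,g')\in\ZZ^3$ the form
\[
f=f_0X_1^2+2f_1X_1X_2+f_2X_2^2,\qquad(f_0,f_1,f_2)=(ng,\alpha Mqw,g'),\qquad f_0f_2-f_1^2=n\beta d.
\]
Direct substitution shows that $\Gamma_0(n)$ preserves the set of these forms with given $d$, with $(g,M)=1$, and with $w$ in its class. Put
\[
\Delta=(QY)^{1/2},\qquad x_0=W/G,\qquad y_0=\Delta/(QG),\qquad R=x_0/y_0=W(Q/Y)^{1/2}.
\]
Let $\chi(f)=\chi(f_0,f_1)\ge0$ be a smooth bump function of width $N^{-\varsigma}$ at $(1,0)$, with $\iint\chi(y,x)y^{-2}\dd x\dd y=1$. On $\Gamma_0(n)\backslash\mathrm{PSL}_2(\RR)$, define
\[
\Theta_q(\mathsf g)=\sum_f\psi_3(d/Y)\chi(\Delta^{-1}f\circ\mathsf g).
\]
We claim that any fixed $L^2$ Sobolev norm $\|\cdot\|_*$, taken for a Haar measure independent of $n$, satisfies
\begin{equation}\label{eq:norm}
\sum_{q\asymp Q}\|\Theta_q\|_*^2\ll N^{O(\varsigma)}\Delta^3(Y+Y^{3/2}Q^{-1/2}).
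\end{equation}

To see this, write $\mathsf g=\gamma\mathsf g'$, with $\gamma\in\Gamma_0(n)\backslash\mathrm{SL}_2(\ZZ)$ and $\mathsf g'$ at height $y$ above the standard fundamental domain. The contributing forms $f\circ\gamma$ lie in a box with sides $O(\Delta/y),O(\Delta),O(\Delta y)$. Their first coefficients are nonzero, so $y\ll\Delta$. They also lie in a lattice $\ZZ v+q\ZZ^3$ of covolume $q^2$, in which all $2\times2$ minors are divisible by $q$. Their number is therefore $O(\Delta^3/q^2)$ if they span $\RR^3$, and $O(y\Delta^2/q)$ if they span a plane. If they span a line, it is $O(Y)$, as $d$ determines them up to sign. In all cases it is $O(y(Y+Y^{3/2}Q^{-1/2}))$.

On the other hand, a form in the box arises from at most $N^{o(1)}\gcd(f_0,f_1,f_2)$ pairs $(q,\gamma)$. Indeed, $q$ divides its determinant, and $\gamma$ is determined up to $O(1)$ choices by a point of $\PP^1(\ZZ/q\ZZ)$ in the kernel of its matrix. So the number of contributing forms, summed over $q$ and $\gamma$, is at most $N^{o(1)}\Delta^3$. Multiplying the two bounds and integrating against $\mathrm dy/y^2$ gives~\eqref{eq:norm}.

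Let $\mathsf n(x)$ and $\bar{\mathsf n}(u)$ be the upper and lower unipotent matrices, and $\mathsf a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. Define $\varphi$ by $\varphi(-w/(Mg),\Delta/(ng))=\psi_2(w/W)\psi_4(g/G)$ for real $w,g$. It is a bump function on $|x|\asymp x_0$, $y\asymp y_0$. Fix a bump function $\psi$ of integral $1$, and put
\[
\mathsf F(\mathsf n(x)\mathsf a(y)\bar{\mathsf n}(u))=\varphi(x,y)\psi(Ru).
\]
The first two coefficients of $f\circ\mathsf n(x)\mathsf a(y)$ are $f_0y$ and $f_1+f_0x$. Hence the weighted number of solutions with our given $q$ is
\begin{equation}\label{eq:inner}
R\int_{\mathrm{PSL}_2(\RR)}\mathsf F\,\Theta_q+O(WYN^{-\varsigma+o(1)}),
\end{equation}
for the Haar measure $y^{-2}\dd x\dd y\dd u$. We split $\Theta_q$ into its constant, tempered, and exceptional parts. The constant part contributes an amount independent of $G$, because $y^{-2}\dd x\dd y$ is a multiple of $\mathrm dw\dd g/g$ by a factor independent of $G$.

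Next, $\mathsf F(\mathsf g)=\mathsf F_0(\mathsf g\,\mathsf a(R))$, where $\mathsf F_0$ has bounded derivatives and is supported in $\mathsf a(x_0)$ times a fixed compact set. Since $Q^{-1/2}\le x_0\le N^\varsigma$, this support meets only $O(N^\varsigma)$ of its translates by $\Gamma_0(n)$. Tempered matrix coefficients at $\mathsf a(R)$ are $\ll R^{-1/2+o(1)}$ times Sobolev norms~\cite{CHH}. So the tempered part contributes $N^{O(\varsigma)}R^{1/2}\|\Theta_q\|_*$ to~\eqref{eq:inner}.

The exceptional part is $\sum_jv_j$, where $v_j$ lies in the representation generated by the $j$th form in an orthonormal basis of Maass forms with eigenvalues $\frac14-\sigma_j^2$, $0<\sigma_j\le\frac14$. Let $\rho_j(h)$ be the Fourier coefficients of this form, normalized as in~\cite{DI}. Every smooth vector $v$ of the representation has an expansion
\[
v(\mathsf n(x)\mathsf a(y))=\sum_{h\ne0}\rho_j(h)|h|^{-1/2}\mathcal W_v(hy)e(hx),
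\]
with $\mathcal W_v(y),\,y\mathcal W_v'(y)\ll|y|^{1/2-\sigma_j-\varsigma}\|v\|_*$; see \cite[\S\S2.4--2.5]{BH}. Apply this to the translates of $v_j$ by $\bar{\mathsf n}(u)$. The integral over $x$ restricts $h$ to $|h|\le K_0=N^{2\varsigma}/x_0\le Q$, up to a negligible error. By partial summation, $v_j$ contributes
\[
\ll N^{O(\varsigma)}x_0y_0^{-1/2}\|v_j\|_*\sum_\pm\int_1^{K_0}(Ky_0)^{-\sigma_j}\Bigl|\sum_{1\le h\le K}\rho_j(\pm h)\Bigr|\frac{\mathrm dK}K .
\]
By \cite[Theorem~7]{DI}, for $\Xi,K\ge1$,
\[
\sum_{n\ll Q}\sum_j\Xi^{4\sigma_j}\Bigl|\sum_{1\le h\le K}\rho_j(\pm h)\Bigr|^2\ll(QK)^\varsigma(Q+K+K^{1/2}\Xi)K.
\]
Take $\Xi=QK^{-1/2}$, and note that $(Ky_0)^{-1}\le\Xi^2W/(QY^{1/2})$. By Cauchy--Schwarz and~\eqref{eq:norm}, the tempered and exceptional parts, summed over $q$, are
\[
\ll N^{O(\varsigma)}QWY\Bigl(\frac{Q+(QY)^{1/2}}W\Bigr)^{1/2}\Bigl(1+\frac W{QY^{1/2}}\Bigr)^{1/4}.
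\]
Since $Q,Y\le W$, this is $\ll N^{O(\varsigma)}QWY((Q/W)^{1/4}+W^{-1/8})$, which is acceptable.
\end{proof}

\section{Counting}\label{sec:counting}

Give $\xi\in\Xs$ the mass $\mu(\xi)=\nu(\xi)\wt(\xi)/\Ls^k$. Call a family of nonnegative functions $\chi_\delta$ on $\Xs$, or of subsets, \emph{negligible} if $\lim_{\delta\to0}\limsup_{B\to\infty}\int\chi_\delta\dd\mu=0$. Let $\omega_\delta(n)$ be the number of prime factors of $n$ in $(B^{\delta^2},B^\delta]$.

\begin{lemma}\label{lem:negligible}
We have $\mu(\Xs)\ll1$, and the following are negligible:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the set $|t|\ge B^{-\delta}s$ in the marked case, and the set $\min_c|\ell_c(s,t)|\le\delta\|s,t\|$ in the unmarked case;
\item the set $|f(\yy)|\le\delta$, for an affine function $f$ that does not vanish identically on $\Hs$;
\item the set $v_p(\eta_E)\ge1/\delta$, for fixed $p$ and $E$;
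\item the function $1-\prod_{p>1/\delta}\theta_p$;
\item in case \textup{(A)}, the function $1_{s\ge B^\eps}|\omega_\delta(\eta_E)/\log(1/\delta)-1|$, for fixed $\eps>0$ and $E\notin\Es_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the following consequence of Henriot's uniform Nair--Tenenbaum bound~\cite{Hen}. Let $Q_i\in\ZZ[X]$ have coefficients $\ll N^{O(1)}$ and a separable product of bounded degree. Let $\mathfrak c$ be the content of this product, and $\mathfrak d$ the absolute value of its discriminant times its leading coefficient. Let $\varrho_i(p)$ count the roots of $Q_i$ modulo $p$. For multiplicative $0\le f_i\le\tau^{O(1)}$, omitting zeros of the $Q_i$,
\begin{equation}\label{eq:henriot}
\sum_{|n|\le N}\prod_if_i(|Q_i(n)|)\ll N\Bigl(\frac{\tau(\mathfrak c)\mathfrak d}{\varphi(\mathfrak d)}\Bigr)^{O(1)}\exp\sum_i\sum_{p\le N,\ p\nmid\mathfrak d}\frac{\varrho_i(p)(f_i(p)-1)}p .
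\end{equation}

\emph{Case (A).} Call the $\eta_E$ with $E\in\Es_0$ \emph{outer} variables. Put them and $N\asymp\|s,t\|$ into dyadic ranges, and apply~\eqref{eq:henriot} to the sum over $s$ of the product of the $r_c$-fold divisor functions of $\ell_c/u_c$, $c\ne0$. The factor $(|t|/\varphi(|t|))^{O(1)}$ has bounded mean. So each box has mass $O(\Ls^{-r_0-1})$ in the marked case and $O(\Ls^{-r_0}|t|/N)$ in the unmarked case. This gives $\mu(\Xs)\ll1$ and (i), where in the unmarked case we sum over intervals of length $O(\delta N)$. The boxes with $N<B^\eps$ have total mass $O(\eps)$. So we may assume $N\ge B^\eps$ and let constants depend on $\eps$.

For (ii), first suppose that the coefficients of $f$ are constant on each $\Es_c$ with $c\ne0$. Outside a set as in (i), $f(\yy)$ is then, up to $o(1)$, a nonzero affine function of the logarithmic position of the box, and the bound for boxes suffices. Otherwise, two coefficients on some $\Es_c$ differ by $a\ne0$. Majorize the condition by a Fej\'er kernel, which is an integral of $e^{iuf(\yy)}$ over $|u|\le1/\delta$ with weight $O(\delta)$. The sum over factorizations of $\ell_c/u_c$ becomes a multiplicative function, of modulus at most $r_c-2+2|\cos(au\log p/2\Ls)|$ at primes. So~\eqref{eq:henriot} gains the factor
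\[
\exp\Bigl(-2\int_0^\eps(1-|\cos(auy/2)|)\frac{\mathrm dy}y+o(1)\Bigr),
\]
whose mean over $|u|\le1/\delta$ tends to $0$ with $\delta$.

A divisibility condition on $\eta_E$ restricts an outer variable, or restricts $s$ to a progression. Hence $p^j\mid\eta_E$ has mass $\ll_pj^{O(1)}p^{-j}$, which gives (iii). For $p\notin\Ss$ with $p\le B^{\eps/4}$, the condition $p\mid\eta_E$ likewise has mass $O(1/p)$. If $\theta_p=0$, then $p$ divides two outer variables, or $p^2\mid\ell_c$ for some $c\ne0$, or $p$ divides $s$ and $t$. This has mass $O(p^{-2})$ for $p\le B^{\eps/4}$, and mass $B^{o(1)}p^{-2}$ for all $p$ by the divisor bound. Since $\prod\eta_E$ has $O(1)$ prime factors above $B^{\eps/4}$, (iv) follows. Finally, with $\Omega=\log(1/\delta)$, \eqref{eq:henriot} bounds the integrals of $\exp(\pm(\omega_\delta(\eta_E)-\Omega)/\sqrt\Omega)$ uniformly for small $\delta$. This gives (v).

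\emph{Case (C).} Name the variables so that $s=u_\infty qw^2$ and $t=u_0d$. The third form is $\alpha qw^2+\beta d=u_cgg'$. We have $k=4$ and $\wt\asymp1/(qwd)$. For $q\ge w$ we apply~\eqref{eq:henriot} in $q$, and each dyadic box in $q,w,d$ has mass $O(\Ls^{-3})$. For $q<w$ we apply it in $w$. The mean of the divisor function over a dyadic range of $w$ is then
\[
\ll\Bigl(\frac{\tau((q,d))\,qd}{\varphi(qd)}\Bigr)^{O(1)}\sum_{m\le B}\frac{\nu(-\alpha\beta qd;m)}m .
\]
The first factor is at most the sum of $\tau(jj_1j_2)^{O(1)}/(j_1j_2)$ over $jj_1\mid q$ and $jj_2\mid d$. Summing over $d$ and $m$ with~\eqref{eq:nu}, we find that $\mu(\Xs)\ll1$ and that $q<B^\eps$ has mass $O(\eps)$.

For $q\ge B^\eps$, the argument of case (A) applies, with outer variables $w,d$ and with $q$ in place of $s$. Two points change. In (iii), $p^j\mid gg'$ implies that $v_p(w)\ge j/4$ or that $q$ lies in one class modulo $p^{j/2-O(1)}$. In (iv), $\theta_p=0$ only if $p\mid d$ and $p\mid qw$.

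\emph{Case (B).} Here $\Hs=\RR^\Es$ and $\wt\asymp\min\{1,s/|t|\}\prod\eta_E^{-1}$, so everything is immediate if $\nu=1$. In type (III), let $g$ be the variable of that fiber, and $d$ the largest variable of the other fiber. The total mass, (iii), and (iv) follow from~\eqref{eq:nu} and $\nu(n;p^jg)\le2\nu(n;g)$. For (i) and (ii), we use the first bound in~\eqref{eq:nu} on dyadic boxes with $d>K$. Its second term has total mass $O(K^{-1/9})$. It remains to treat $d\le K$ for fixed $K$. If the other fiber has two variables, then $k=3$ and the mass is $O_K(1/\Ls)$. If it has one, then $Z$ is a line and $k=2$. We have excluded the case that $n=\gamma u_c\ell'$ is a square, and otherwise $\sum_{g\le B^{c_1}}\nu(n;g)/g\ll_n\Ls$. So the mass is again $O_K(1/\Ls)$.
\end{proof}

Call $\yy\in\Hs$ \emph{generic} if its coordinates are positive, those belonging to the same fiber are distinct, and, in the marked case, $\sum_{E\in\Es_0}m_Ey_E<y_F$. In the marked case, let $\psi(x)=1/|x|$ and $I(\psi)=2$. In the unmarked case, let $\psi$ be continuous with compact support in $\RR\setminus\Sigma$, and $I(\psi)=\int\psi$.

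\begin{prop}\label{prop:base}
Suppose that $\Phi_p$ is supported in $X^\circ(\QQ_p)$ for $p\in\Ss$, and let $\Psi=\prod_{p\in\Ss}\Psi_p$. Let $\phi$ be continuous on $\RR^\Es$ and supported sufficiently close to a generic point. Then
\[
\sum_\xi\Psi(s,t)\frac{\psi(t/s)}{s^2}\,\phi(\yy)\,\nu(\xi)\prod_{p\notin\Ss}\theta_p(\xi)\prod_E\eta_E^{m_E-1}
=\Bigl(c_\fin(\Phi)I(\psi)\int_\Hs\phi+o(1)\Bigr)\Ls^k.
\]
Here the $\eta_E$ are prime to $\Ss$, and $u_c$ is the signed $\Ss$-part of $\ell_c(s,t)$, which is bounded on the support of $\Psi$.
\end{prop}
\begin{proof}
Fix a large $p_0$. We allow errors that are $o(\Ls^k)$ as $B\to\infty$ and then $p_0\to\infty$. By Lemma~\ref{lem:negligible}(iv), we may drop the $\theta_p$ with $p>p_0$. We may also include or exclude the $\xi$ for which variables of different fibers share a prime $p>p_0$. By Lemma~\ref{lem:negligible}(iii), we may bound the valuations at $p\le p_0$. By~\eqref{eq:density}, the sum then has the same shape, with $\Ss$ enlarged by these primes and without the factors $\theta_p$. The function $\Psi$ and the $|u_c|$ are periodic modulo some $M$ whose prime factors are those in $\Ss$.

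Consider the fibers over $\Sigma'$ in case (A), and the third fiber in case (C). In each of them, eliminate the largest variable and let $q_c$ be the product of the others. Then~\eqref{eq:torsor} becomes the condition $q_c\mid\ell_c(s,t)$. Call the remaining $\eta_E$, together with $s$ in case (A), the \emph{free} variables. They correspond to a basis of the integral linear forms on $\Hs$, and $\yy$ is within $O(1/\Ls)$ of $\Hs$. So we may assume that $\phi$ is a product of smooth functions of their normalized logarithms. All variables exceed $B^\eps$ for some $\eps>0$.

\emph{The main term.} Replace each condition $q_c\mid\ell_c$ by the factor $1/q_c$, and $\nu$ by $1$. Let $\varkappa=\varphi(M)/M$. Each free $\eta_E$ now has weight $1/\eta_E$ and contributes a factor $\varkappa\Ls$. Suppose that $t$ or $s$ is a product $u_c\prod\eta_E^{m_E}$ of free variables. It then has weight $1/|u_c|$, while the set $u_c\prod_{p\in\Ss}\ZZ_p^\times$ has measure $\varkappa/|u_c|$. By the last assertion of Lemma~\ref{lem:fibers}, at least one of $s,t$ is summed directly or contains a variable with exponent $1$. Since $\Psi$ is invariant under units, it is therefore averaged with respect to Haar measure. We obtain
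\[
\varkappa^{\sum_c(r_c-1)}\Bigl(\int\Psi\dd s\dd t\Bigr)I(\psi)\Ls^k\int_\Hs\phi+o(\Ls^k).
\]
By~\eqref{eq:Psi}, this gives the stated main term as $p_0\to\infty$.

It remains to justify the replacement. In case (B), this is Lemma~\ref{lem:roots} with partial summation; restoring the excluded squares costs a negative power of $B$. In case (C), it is Proposition~\ref{prop:cubic} after a smooth dyadic partition, the hypotheses following from genericity.

\emph{Case (A), unmarked.} We argue as in~\cite{Dan}. We may take $\psi$ to be a step function and the $q_c$ pairwise coprime; the latter changes the main term by a factor $1+O(1/p_0)$. Let $s\asymp N$. Since $\sum(1-1/r_c)\le2$, genericity gives $\prod q_c\le N^{2-\eps}$. The divisibility conditions define a lattice of covolume $\prod q_c$, with a shortest vector $v\ll N^{1-\eps/2}$. Counting its points in a class modulo $M$ and in a convex region has error $O(N/|v|)$. If no $\ell_c(v)$ vanishes, then $v$ determines the free $\eta_E$ up to $N^{o(1)}$ choices, and the total error is $N^{2-\eps/2+o(1)}$. If $\ell_c(v)=0$, there are at most $N^{4/5+o(1)}$ choices, and the total is $N^{9/5+o(1)}$.

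\emph{Case (A), marked.} If $\prod q_c\le sB^{-\eps}$ on the support of $\phi$, we take the $q_c$ pairwise coprime and sum over $s$ by the Chinese remainder theorem. This applies whenever $\sum_{c\ne0}(1-1/r_c)\le1$. Otherwise, by~\eqref{eq:four}, the numbers $r_c>1$ with $c\ne0$ are $(2,2,2)$ or $(2,3)$, and $t/u_0$ is a single variable. A fiber with $r_c=2$ carries the weight
\[
W(n)=\sum_{a\mid n,\ (a,M)=1}\phi_1(\log a/\Ls),\qquad n=|\ell_c(s,t)|,
\]
in which $a\le s^{1/2}$. Define $W^\sharp$ in the same way by a smooth $\phi_1^\sharp$ with $\int\phi_1^\sharp=\int\phi_1$, supported on positive numbers so small that the previous argument applies with $W^\sharp$. The main terms agree, so we must show that $\beta=W-W^\sharp$ contributes $o(\Ls^k)$.

By Lemma~\ref{lem:negligible}(v), we may insert the factor $\omega_\delta(n/a)/\log(1/\delta)$ into both $W$ and $W^\sharp$, with $\delta$ small and fixed. Up to a constant, this replaces $\beta(n)$ by the sum of $\beta(n/p)$ over the primes $p\mid n$ in $(B^{\delta^2},B^\delta]$. Split $p$, $s$, and $t$ into dyadic ranges. On a class $m$ modulo $r\le\Ls^A$, the mean of $\beta$ is
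\[
\sum_{(a,M)=1,\ (a,r)\mid m}\frac{(a,r)}a(\phi_1-\phi_1^\sharp)(\log a/\Ls).
\]
This is bounded by a negative power of $B$, because the two integrals agree. The error in summing $\beta$ over a progression is $O(s^{1/2})$. Thus Proposition~\ref{prop:three} applies, with $f_3=1$ and an arbitrary third form in the case $(2,3)$. Partial summation in $s$ and $t$ completes the proof.
\end{proof}

\section{The leading constant}\label{sec:constant}

\begin{prop}\label{prop:bundle}
Let $\phi$ be continuous on $\Hom(\Pic X,\RR)$. Sum over the $P\in V(\QQ)\setminus\Ts$ with $H(P)\le B$ and $h_P(T)\ge-c_0$, and with $|x|\le1$ if two fibers are marked. Then
\[
\sum_P\Phi(P)\phi(h_P/\Ls)=\Bigl(c_\fin(\Phi)\sum_{A\in\As}\tau_A(\Phi_\infty)\int_{\Pi_A\cap\{h(T)\ge0\}}\phi+o(1)\Bigr)B\Ls^k .
\]
\end{prop}
\begin{proof}
If $\Ts$ is defined by the other bundle, we do not remove it at first. Smooth fibers over $\Sigma$ contain $O(B)$ of our points, since $L.F=1$. By Lemmas~\ref{lem:upper} and~\ref{lem:negligible}, we may discard the points with $H(P)\le\delta B$, those above negligible sets, and, in the marked case, those with $\lambda_{E,\infty}(P)\ge1/\delta$ for some $E\in\Es_0$. In particular, we may assume that $\Phi_p$ is supported in $X^\circ(\QQ_p)$ for $p\in\Ss$, with $H_p$ constant on the support. In the unmarked case, we may also assume that $\Phi_\infty$ vanishes near $\pi^{-1}(\Sigma)$.

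For each remaining $P$, there is an $A\in\As$ such that $\lambda_{C,\infty}(P)=O_\delta(1)$ for all components $C\notin A$ of $D\cup\pi^{-1}(\Sigma)$. So $h_P/\Ls$ is within $o(1)$ of the point of $\Hom(\Pic U_A,\RR)$ that corresponds to $(1,\yy)$ under Lemma~\ref{lem:lattice}. As $P\in V$, this point is within $o(1)$ of $\Pi_A$. By~\eqref{eq:T}, its value on $T$ is $\log(\wt B)/\Ls+o(1)$, an affine function of $\yy$ with constant term $1$. By Lemma~\ref{lem:negligible}(ii) and a partition of unity, we may therefore assume that $\phi$ is supported near a generic interior point of a single $\Pi_A$ at which $h(T)>0$. There $h(C)>0$ for $C\in A$, so the points counted tend to $D_A(\RR)$.

Fix $\xi$ with $\yy$ near this point. Then $H_\fin=\prod_pH_p$ is fixed. In the marked case, \eqref{eq:corner} gives $H_\infty\sim|x(z-\zeta)|/\kappa$ near $D_A$, where $4\kappa$ is the mass of $\tau_A$. Conversely, by~\eqref{eq:corner} and the proof of Lemma~\ref{lem:lattice}, every real $z$ with $|x(z-\zeta)|\asymp_\delta B/H_\fin$ has $|u_1|,|u_2|\le B^{-\eps}$. So, up to a factor $1+o(1)$ in the endpoints, the condition $\delta B<H\le B$ places $z-\zeta$ in two intervals of total length
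\[
(1-\delta)\frac{2\kappa}{|x|}\frac B{H_\fin}.
\]
In the unmarked case, $H_\infty\sim|z|/\kappa(x)$ with $\tau_A=2\kappa(x)\dd x$, and the length is $(1-\delta)2\kappa(x)B/H_\fin$.

By Lemma~\ref{lem:local}(ii) and inclusion--exclusion, the weighted number of rational $z$ in these intervals that satisfy the conditions at all primes equals the adelic volume, up to $O(\nu(\xi)B^{o(1)})$. This error also covers the points on horizontal negative curves. It is acceptable since $\wt B\ge B^\eps$. By~\eqref{eq:density}, the volume at the primes is
\[
H_\fin\,s^{-2}\,\Psi(s,t)\,\nu(\xi)\prod_{p\notin\Ss}\theta_p(\xi)\prod_E\eta_E^{m_E-1}.
\]
Now apply Proposition~\ref{prop:base}, with $\psi=2\kappa\Phi_\infty|_{D_0}$ in the unmarked case, and let $\delta\to0$.

Finally, suppose that $\Ts$ is defined by the other bundle, by the condition that $\gamma x'$ is a square. Then $\Ts$ avoids the open and closed subset of $\Us(\ZZ_p)$ on which $\gamma x'$ is a nonsquare unit, whose relative measure tends to $1/2$ as $p\to\infty$. Applying what we have proved to the complements of these sets at arbitrarily many primes shows that $\Ts$ contributes $o(B\Ls^k)$.
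\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:abstract} and~\ref{thm:main}]
For each bundle, every maximal face of $D'$ occurs exactly once in Proposition~\ref{prop:bundle}, if we add the version with $s,t$ exchanged when two fibers are marked. The hyperplanes $h(T_i)=0$ have measure zero in each $\Pi_A$. Count the points with $h_P(T_1)\ge-c_0$ using $\pi_1$. By~\eqref{eq:cover}, the others can be counted using $\pi_2$, with $\phi$ approximating the indicator function of $h(T_1)<0$ from above and below. As $h(T_1+T_2)\ge0$ on $\Pi_A$, the two integrals add up to $\alpha_A$. Summing over the connected components $D'$, and keeping those with $k=b-1$, gives Theorem~\ref{thm:abstract}.

For the positivity of $c$, choose a face $A$ of maximal dimension such that all other components of $D$ are $(-2)$-curves. Contracting these gives a $\QQ$-factorial projective surface. Its ample cone shows that $\Pi_A$ has nonempty interior, so $\alpha_A>0$.
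\end{proof}

\section{The exceptional pair}\label{sec:exception}

\begin{proof}[Proof of Theorem~\ref{thm:exception}]
With $d=a^2+gg'$, the map
\[
(g:a:g')\mapsto(dg:ag^2:g^3:da:dg')
\]
identifies $\PP^2\setminus\{(0:0:1)\}$ with $U=S\setminus Z$, and $V$ is given by $dg\ne0$. Normalize a rational point of $V$ so that $g>0$ and $a$ are coprime integers. It is integral at $p$ if and only if $\max\{|ag^2|_p,|dg'|_p\}\le\max\{|d|_p,|g^3|_p\}$, and this holds if and only if $g'\in\ZZ_p$. An integral point has $(d,g)=1$ and height $\max\{|dg|,g^3,|da|\}$. This height is log-anticanonical, since $|L|$ is base point free and gives the projection from $Z$.

The two conic bundles are $(g:a)$ and $(d:g^2)$. Only the second has a multiple fiber in $U$, namely $g=0$, and this has type (III). Along it $d=a^2$, so $\gamma$ is a square. Hence $\Ts$ is the set on which $d$, or equivalently $x_0x_2$, is a square. By Theorem~\ref{thm:abstract}, its complement contributes $(c+o(1))B\Ls^2$.

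Let $\varrho(g)$ be the number of square roots of $1$ modulo $g$. The points with $d=m^2$ contribute
\[
\sum_{g\le B^{1/3}}\varrho(g)\sum_{\substack{m^2\le B/g\\(m,g)=1}}\Bigl(\frac{2B}{m^2g}+O(1)\Bigr)
=2\zeta(2)B\sum_{g\le B^{1/3}}\frac{\varrho(g)}g\prod_{p\mid g}\Bigl(1-\frac1{p^2}\Bigr)+O(B^{3/4}).
\]
The Dirichlet series of the last sum has a double pole, and its Euler factor there is $1+2/p+2/p^2$, also for $p=2$. So the sum is asymptotic to
\[
\frac12\Bigl(\frac\Ls3\Bigr)^2\prod_p\Bigl(1-\frac1p\Bigr)^2\Bigl(1+\frac2p+\frac2{p^2}\Bigr),
\]
which gives the stated constant.

A curve has $\tau_p$-measure zero, so by Theorem~\ref{thm:abstract} it contains $o(B\Ls^2)$ of our points outside $\Ts$. If it lies in a fiber of $(d:g^2)$, it contains $O(B)$ points in all. Otherwise it contains $O(1)$ points for each pair $(m,g)$, hence $O(B^{2/3})$ points of $\Ts$. Shrinking $V$ therefore does not change the formula.
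\end{proof}

\end{document}
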